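# Polynomial Mixing of the Planar Ising Model from a Random Start using Contour Decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Glauber dynamics for the Ising model on the $n\times n$ torus, started from independent unbiased spins, reaches equilibrium in time polynomial in $n$ at every positive temperature below the critical one. From the worst start the mixing time is exponential, because a bottleneck separates the plus and minus phases. Earlier polynomial bounds select a phase in advance, through the boundary condition or the initial state. We show that this bottleneck is the only one: functions invariant under the global spin flip satisfy a Poincaré inequality with a polynomial constant. This proves the two-dimensional case of a conjecture of Levin, Luczak and Peres on truncated dynamics. The proof writes the Gibbs measure as a mixture indexed by its long interfaces. The main new ingredient is a way to transport and shorten these interfaces across free energy barriers of size $O(\log n)$.

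## 1. Introduction

Local Markov chains are slow on distributions with several modes. The standard example is the Ising model on a torus at low temperature, where Glauber dynamics needs exponential time to pass from one phase to the other. A chain started from fair coin flips never has to make this passage, since symmetry already gives the two phases their correct weights. One therefore expects it to mix quickly. The difficulty is that it first develops a pattern of plus and minus domains, which may include stripes winding around the torus, and one must show that no such pattern is a trap.

On the complete graph, Levin, Luczak and Peres [13] proved rapid mixing after folding the dynamics onto one phase. They conjectured that a suitably truncated dynamics also mixes in polynomial time on the torus. The closest lattice result is due to Marcelli and Martinelli [19]. For a square with free boundary at sufficiently low temperature, they showed that the spectral gap on flip-invariant functions is much larger than the full gap.

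Stronger bounds are known once a phase is selected. For a square with plus boundary, the bounds of [21, 17] were recently improved to a polynomial by Ganguly and Gheissari [4]. Gheissari and Sinclair [6] proved fast mixing on the two-dimensional torus from a random ground state, and Gheissari and Sly [7] proved rapid convergence from sufficiently biased independent spins. An unbiased start favors neither phase, and a straight stripe has no curvature to make it shrink. We know of no earlier polynomial or quasi-polynomial bound in this setting.

Our starting point is the analysis of Sequential Monte Carlo by Lee and Santana-Gijzen [12]. They write a measure as a mixture whose component Dirichlet forms are dominated by the full one, and split the variance into intra-mode and inter-mode parts. Local functional inequalities then control the first part, although the chain is free to leave a component. Related ideas appear in [18, 5, 16]. We apply this twice, first to the mixture over boundary conditions of a small box and then to the mixture over long interfaces. The inter-mode bound in [12] grows with the reciprocals of the mixture weights, which are exponentially small here. We replace it by a dynamical form of the Peierls argument.

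### 1.1 Overview of Glauber Dynamics

Let $\mathbb T=(\mathbb Z/n\mathbb Z)^2$ with $n\ge3$, and let
$$\mu(\sigma)\propto\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y\Big),\qquad \sigma\in\{\pm1\}^{\mathbb T}.$$
Throughout, $\beta>\beta_c=\frac12\log(1+\sqrt2)$. In Glauber dynamics each spin is resampled at rate one from its conditional law given the others. We write $P_t$ for the semigroup, $\mathscr L$ for its generator, and $\mathscr E(f,f)=-\langle f,\mathscr Lf\rangle_\mu$. A function or law is *symmetric* if it is invariant under $\sigma\mapsto-\sigma$.

### 1.2 Notation

Positive constants $c,C$ depend only on $\beta$ and may change from line to line. In Sections 4–9, $n$ is sufficiently large.

Let $\mathbb T^*$ be the dual torus, whose faces are the sites of $\mathbb T$. Distances are Euclidean. The *box* $Q_k(x)$ is the square subgraph of $\mathbb T^*$ of side $2k$ centered at $x$, and its *ring* is its boundary cycle. For an edge set $F$, let $V(F)$ be its set of endpoints and $\partial F$ its set of vertices of odd degree. Call $F$ *even* if $\partial F=\varnothing$. Symmetric difference is written $\oplus$.

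Encode the pair $\{\sigma,-\sigma\}$ by the set $\eta$ of dual edges separating unequal spins. This identifies such pairs with the set $\Omega$ of mod 2 sums of face boundaries, and
$$\mu(\eta)\propto w^{|\eta|},\qquad w=e^{-2\beta}.$$
A spin flip adds a face boundary. Its rate lies in $[c,1]$ and depends only on the edges of $\eta$ on that face. Symmetric functions are thus functions on $\Omega$. For $A\subset\Omega$, write $\mathscr E(A)=\mathscr E(1_A,1_A)$ for the stationary flow out of $A$.

In an even set, pair the two edges at each vertex of degree two. At each vertex of degree four, pair north with east and south with west. This splits the set into closed trails, called *contours*, which become simple closed curves after rounding corners. If a contour is not contained in a box $Q$, its maximal arcs in $Q$ are called *strands* of $Q$.

### 1.3 Organization of paper

Section 2 states the main result, Section 3 gives applications, and Section 4 outlines the proof. Section 5 collects equilibrium estimates, and Section 6 turns them into local regularity of interfaces. Sections 7 and 8 contain the intra-mode and inter-mode bounds, which are combined in Section 9.

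## 2. Main Result

**Theorem 1.** *For every $\beta>\beta_c$ there is $C_*<\infty$ such that, for all $n\ge3$ and all symmetric $f$,*
$$\operatorname{Var}_\mu(f)\le n^{C_*}\,\mathscr E(f,f).$$

The proof is in Section 9. The theorem gives polynomial mixing from every symmetric initial law.

**Corollary 2 (Mixing from a Random Start).** *Let $\nu$ be symmetric, for example uniform on $\{\pm1\}^{\mathbb T}$. Then for $0<\epsilon<1$,*
$$t\ge n^{C_*}\big((2\beta+1)n^2+\log(1/\epsilon)\big)\quad\text{implies}\quad\|\nu P_t-\mu\|_{\rm TV}\le\epsilon.$$

*Proof.* The density $f=d\nu/d\mu$ is symmetric, and $P_t$ preserves symmetry. Hence $\|P_tf-1\|_{L^2(\mu)}\le e^{-t/n^{C_*}}(\min_\sigma\mu(\sigma))^{-1/2}$. Finally, $\min_\sigma\mu(\sigma)\ge2^{-n^2}e^{-4\beta n^2}$. ∎

Taking $\nu=\frac12(\delta_\sigma+\delta_{-\sigma})$ shows that every symmetric observable, such as the energy or the absolute magnetization, equilibrates in polynomial time from every configuration $\sigma$.

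**Remark 3.** Our exponent depends on $\beta$, and we do not determine its sharp value. In higher dimensions the statement is expected to fail at low temperature, because flat interfaces are rigid; see the discussion in [6].

## 3. Applications

### 3.1 Truncated Dynamics

From each pair $\{\sigma,-\sigma\}$ choose the member with nonnegative magnetization, breaking ties by a fixed rule. The *folded dynamics* makes a Glauber update and replaces the result by the chosen member of its pair. Up to ties, this is the truncation used on the complete graph in [13].

**Corollary 4.** *For every $\beta>\beta_c$, the folded dynamics on $\mathbb T$ has worst-case mixing time at most $Cn^{C_*+2}$.*

*Proof.* Started at $\sigma$, its law is the image of $\frac12(\delta_\sigma+\delta_{-\sigma})P_t$. Apply Corollary 2. ∎

### 3.2 A Single Slow Mode

Let $0=\lambda_1<\lambda_2\le\lambda_3\le\cdots$ be the eigenvalues of $-\mathscr L$ on all functions. The bottleneck between the phases makes $\lambda_2$ exponentially small in $n$.

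**Corollary 5.** *For every $\beta>\beta_c$, we have $\lambda_3\ge n^{-C_*}/100$.*

*Proof.* Choose an orthonormal eigenbasis of symmetric and antisymmetric functions. If the bound fails, Theorem 1 forces the second and third eigenfunctions $f_2,f_3$ to be antisymmetric. For a unit vector $f$ in their span, $|f|$ is symmetric and $\mathscr E(|f|,|f|)\le\lambda_3$. Thus $\operatorname{Var}|f|\le1/100$ and $\||f|-1\|_2\le50^{-1/2}$.

Put $g=(f_2+f_3)/\sqrt2$. Rounding $f_2,f_3$ to $\pm1$ rounds $|g|$ to $0$ or $\sqrt2$. So, pointwise,
$$\sqrt2-1\le\big||g|-1\big|+2^{-1/2}\big(\big||f_2|-1\big|+\big||f_3|-1\big|\big).$$
Taking norms gives $\sqrt2-1\le(1+\sqrt2)/\sqrt{50}$, which is false. ∎

## 4. Overview of Proof

Fix a threshold $L$, a large multiple of $\log n$. A connected component of an edge set is *large* if its diameter is at least $L$, and *small* otherwise. A *mode* is an element $\Gamma\in\Omega$ all of whose components are large. Let $\Omega_\Gamma$ be the set of $\eta$ whose large components form $\Gamma$. Then
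$$\mu=\sum_\Gamma\mu(\Omega_\Gamma)\,\mu_\Gamma,\qquad\mu_\Gamma=\mu(\cdot\mid\Omega_\Gamma).$$
Almost all the mass lies in $\Omega_\varnothing$. By Cheeger's inequality, it suffices to show that no set $A\subset\Omega$ with $\mu(A)\le\frac12$ has very small relative flow $\mathscr E(A)/\mu(A)$. There are three steps.

1. Boxes of side $O(\log n)$ have polynomial Poincaré constants under every boundary condition. So if $A$ has small relative flow, then $\mu(\cdot\mid A)$ is in equilibrium on that scale. Its interfaces are locally straight and do not approach one another (Lemma 9).
2. The intra-mode variance of $1_A$ is then small, so $A$ is nearly a union of sets $\Omega_\Gamma$ (Proposition 10).
3. A union of nonempty modes cannot have small relative flow (Proposition 14). If there are several interfaces, we translate one until it approaches another, which step 1 forbids. If there is only one, we delete a piece from its top and a piece from its bottom, and slide the two remaining arcs together. This gains a large factor in weight.

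In step 3 an arc is translated one edge at a time. Each intermediate interface is cut at only two places, so its weight is at least a polynomial fraction of the original weight.

## 5. Equilibrium Bounds

### 5.1 Correlation inequalities

Let $G$ be a subgraph of $\mathbb T^*$ or a finite subgraph of $\mathbb Z^2$. Put
$$Z_S(G)=\sum_{F\subset G:\ \partial F=S}w^{|F|},\qquad Z(G)=Z_\varnothing(G),\qquad\langle S\rangle_G=\frac{Z_S(G)}{Z(G)}.$$
Let $\mathbf P_G$ be the law on even subsets of $G$ proportional to $w^{|F|}$. By the high-temperature expansion, $\langle S\rangle_G$ is the correlation of the spins in $S$ for the free Ising model on $G$ at $\beta^*=\tanh^{-1}w<\beta_c$. We use the following published facts.

* **(F1)** The Griffiths inequalities [3] say that $\langle S\rangle_G$ increases with $G$ and that $\langle S\oplus S'\rangle_G\ge\langle S\rangle_G\langle S'\rangle_G$.
* **(F2)** For any nonnegative couplings, $\langle xyuv\rangle\le\langle xy\rangle\langle uv\rangle+\langle xu\rangle\langle yv\rangle+\langle xv\rangle\langle yu\rangle$ [11]. If a box $Q$ contains $x$ but not $y$, then $\langle xy\rangle_G\le\sum_{u\in\text{ring}}\langle xu\rangle_Q\langle uy\rangle_G$ [15].
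* **(F3)** The limit $\tau(x)=-\lim_k k^{-1}\log\langle0,kx\rangle_{\mathbb Z^2}$ extends to a norm on $\mathbb R^2$, and $\langle xy\rangle_{\mathbb Z^2}\le e^{-\tau(x-y)}$. For some $\kappa>0$ the sharp triangle inequality holds [22, Proposition 2.1]:
$$\tau(x)+\tau(y)-\tau(x+y)\ge\kappa\,(|x|+|y|-|x+y|).$$
* **(F4)** The law $\mathbf P_G$ is that of a uniform even subgraph of the free FK–Ising configuration $\phi_G$ at $\beta^*$ [8], and $\phi_G(x\leftrightarrow y)=\langle xy\rangle_G$. For $G\subset\mathbb Z^2$, the FK cluster of a given vertex has at least $k$ edges with probability at most $Ce^{-ck}$ [9].

By (F1)–(F4), every $G\subset\mathbb T^*$ satisfies
$$\langle xy\rangle_G\le Ce^{-c|x-y|},\qquad\mathbf P_G(\text{some component has diameter}\ge k)\le Cn^4e^{-ck}.\tag{1}$$
We also need the standard lower bound
$$\langle ab\rangle_{Q_s(x)}\ge e^{-\tau(a-b)-o(s)}\quad\text{uniformly in }a,b\in Q_s(x).\tag{2}$$
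To see it, fix $\theta>0$. Choose finitely many lattice vectors $v$ with $\theta$-dense directions such that $\langle0v\rangle\ge e^{-(1+\theta)\tau(v)}$ already holds in a bounded box. Join $a$ to $b$ by copies of one such $v$, kept away from the ring, and $O(\theta s)$ single edges. Apply (F1) and let $\theta\to0$.

### 5.2 Weights of interfaces

For a vertex set $V$ and an edge set $F$, define
$$\zeta(V)=\frac{Z(\mathbb T^*\setminus V)}{Z(\mathbb T^*)},\qquad W(F)=w^{|F|}\zeta(V(F)).$$
Both are translation invariant and decreasing under inclusion. The elements of $\Omega_\Gamma$ are the sets $\Gamma\cup\omega$, where $\omega\subset\mathbb T^*\setminus V(\Gamma)$ is even and has only small components. So (1) gives, once $L\ge C\log n$,
$$\mu(\Omega_\varnothing)\ge\tfrac9{10},\qquad\tfrac12W(\Gamma)\le\mu(\Omega_\Gamma)\le2W(\Gamma).\tag{3}$$

**Lemma 6.** *For all $V,V'$, we have $\zeta(V\cup V')\ge\zeta(V)\zeta(V')$ and $\zeta(V)\ge16^{-|V|}$. If $\operatorname{dist}(V,V')\ge C\log n$, then $\zeta(V\cup V')\le2\zeta(V)\zeta(V')$.*

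*Proof.* Adding an edge $xy$ to $G$ multiplies $Z(G)$ by $1+w\langle xy\rangle_G\in[1,2]$. Restoring the edges at $V$ one by one writes $1/\zeta(V)$ as a product of at most $4|V|$ such factors. Doing so with $V'$ deleted gives $\zeta(V')/\zeta(V\cup V')$. This can only remove factors or, by (F1), decrease them. The first two claims follow.

Let $r=\operatorname{dist}(V,V')$, and turn on the couplings at $V'$ continuously. The derivative of $\langle xy\rangle$ in the coupling of $uv$ is $\langle xyuv\rangle-\langle xy\rangle\langle uv\rangle$, which is at most $Ce^{-cr}$ by (F2) and (1). The two products therefore differ by a factor of at most $\exp(Cn^4e^{-cr})$. ∎

### 5.3 Boxes with arbitrary boundary conditions

The next lemma uses the random-line method of Pfister and Velenik [22]. Parts 2 and 3 are linear-scale versions of estimates of Coquille and Velenik [2].

**Lemma 7.** *There are $\delta\in(0,\frac1{10})$ and $C_0$, depending only on $\beta$, with the following property. Fix $\varepsilon>0$. Let $Q=Q_s(x)$ with $\log n\le s\le n/4$, and condition $\mu$ on any configuration of the edges outside $Q$.*

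1. *With probability at least $1-Cn^4e^{-ck}$, the edges of $\eta\cap Q$ that are not on strands have no component of diameter at least $k$.*
2. *With probability at least $1-e^{-c\varepsilon s}$, any points $u,v,y$ visited in this order by a strand satisfy*
$$|u-v|+|v-y|\le|u-y|+\varepsilon s.\tag{4}$$
3. *With probability at least $1-e^{-cs}$, at most one strand comes within $\delta s$ of $x$.*
4. *With probability at least $1-e^{-s}$, at most $C_0s$ edges of $\eta\cap Q$ are connected to the ring.*

*Proof.* The set $\eta\cap Q$ has a prescribed boundary $S$ on the ring, and subject to this its law is proportional to $w^{|\eta\cap Q|}$.

A strand can be followed from the edge by which it enters $Q$. At each vertex, first examine the partner of the incoming edge under the degree-four rule. If the partner is absent, examine the other two edges until the outgoing one is found. The only present edges revealed are those of the strand. After all strands have been followed, the remaining edges have law $\mathbf P_G$ on the unexamined graph $G$. Part 1 follows from (1).

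Consider any exploration of a graph $G$ whose outcome is a set $\Delta$ of examined edges and a subset $F$ of present ones. Different outcomes are disjoint events, so
$$\sum_{(\Delta,F):\ \partial F=\{a\}\oplus\{b\}}w^{|F|}Z(G\setminus\Delta)\le\langle ab\rangle_G\,Z(G).\tag{5}$$
Now follow $j$ edge-disjoint arcs of strands in succession, with prescribed starting and stopping edges and with endpoints $a_i,b_i$. Let $S'=\bigoplus_i(\{a_i\}\oplus\{b_i\})$. The unexamined graph $G$ contributes
$$Z_{S\oplus S'}(G)\le Z(G)\langle S\oplus S'\rangle_Q\le Z(G)\frac{\langle S\rangle_Q}{\langle S'\rangle_Q}$$
by (F1). Apply (5) to the arcs in reverse order and divide by $Z_S(Q)$. The probability of finding the arcs is at most
$$\exp\Big(-\sum_i\tau(a_i-b_i)\Big)\Big/\langle S'\rangle_Q.\tag{6}$$
We use $j=4$, so there are $s^{O(1)}$ prescriptions to sum over.

For part 2, split a strand from $a$ to $b$ at $u,v,y$. If (4) fails, the four $\tau$-lengths sum to at least $\tau(a-b)+\kappa\varepsilon s$ by (F3). Then (2) bounds (6) by $e^{-\kappa\varepsilon s+o(s)}$.

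For part 3, take $x=0$ and let $y_1,\dots,y_4$ be the ends of two strands that come within $\delta s$ of it. Split each strand at such a point. The numerator of (6) is at most $\exp(-\sum\tau(y_i)+C\delta s)$. Two of the four ends, say $y_i,y_j$, subtend an angle of at most $\pi/2$, so $|y_i|+|y_j|-|y_i-y_j|\ge s/2$. Pair these two, and pair the other two. By (F1), (F3) and (2), the denominator is at least $\exp(-\sum\tau(y_i)+\kappa s/2-o(s))$. Take $\delta$ small.

For part 4, add mod 2 a fixed set of ring edges with boundary $S$. This reduces to $\mathbf P_Q$ at a cost $e^{Cs}$ and changes no edge off the ring. Pass to $\phi_Q$ using (F4), and open the ring at a further cost $e^{Cs}$. The probability of having $k$ edges connected to the ring is then at most $e^{Cs-ck}$. ∎

## 6. Local Poincaré Bounds & Regular Interfaces

We use one classical dynamical estimate, proved by canonical paths [20, 1].

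* **(F5)** Glauber dynamics on any subset of a $k\times k$ square, with any boundary condition, has Poincaré constant at most $e^{Ck}$.

Our first use of the mixture decomposition transfers estimates from $\mu$ to a set $A$, however small its measure.

**Lemma 8.** *Suppose an event $E$ has conditional probability at most $\theta$ given any configuration outside $Q_k(x)$. Then every $A\subset\Omega$ satisfies*
$$\mu(A\cap E)\le\theta\mu(A)+e^{Ck}\mathscr E(A).$$

*Proof.* Write $\mu$ as the mixture of its conditional laws given the outside of the box, and let $a$ be the conditional probability of $A$. The averaged Dirichlet forms of the components are at most $\mathscr E$. So (F5) bounds the intra-mode variance $\mu[a(1-a)]$ by $e^{Ck}\mathscr E(A)$. The conditional probability of $A\cap E$ is at most $\min(a,\theta)\le a\theta+a(1-a)$. Now average. ∎

We next fix the scales. Choose $\varepsilon>0$ sufficiently small and then $K$ sufficiently large, both in terms of $\beta$. Put
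$$s=\lceil K\log n\rceil,\qquad m=\lfloor\delta s/10\rfloor,\qquad h=\lceil\varepsilon^{1/3}s\rceil,$$
so that $\log n\le\varepsilon s\ll\sqrt\varepsilon\,s\ll h\ll m$. The constants $c,C$ do not depend on $\varepsilon$, $K$ or $L$. We assume $10s\le L\le n/10$.

An arc of a contour is *short* if it lies in some box $Q_s(x)$. A mode $\Gamma$ is *regular* if the following hold.

* **(R1)** Each component consists of one contour, its *spine*, together with *decorations* of diameter at most $\varepsilon s$. The decorations are the components that remain after deleting the edges of the spine.
* **(R2)** Inequality (4) holds along every short arc of a spine.
* **(R3)** Any two visits of spines to points within distance $\delta s$ belong to the same spine and are joined by a short arc.
* **(R4)** Each box $Q_h(x)$ contains at most $C_0h$ edges of $\Gamma$.

Let $\mathrm{Irr}$ be the union of $\Omega_\Gamma$ over modes that are not regular.

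**Lemma 9.** *Every $A\subset\Omega$ satisfies $\mu(A\cap\mathrm{Irr})\le n^{-10}\mu(A)+e^{Cs}\mathscr E(A)$.*

*Proof.* Suppose that $\eta$ satisfies parts 1–3 of Lemma 7, with $k=\varepsilon s$, in every $Q_s(x)$, and part 4 in every $Q_h(x)$. By Lemma 8 and a union bound, it suffices to show that its mode is regular.

Call a contour long if its diameter exceeds $\varepsilon s$. By part 1, no long contour lies in a box $Q_s(x)$, so its short arcs are parts of strands. Parts 2 and 3 therefore give (R2) and (R3) for all long contours.

A strand of $Q_s(x)$ that comes within $\delta s$ of $x$ belongs to a long contour. Hence, after deleting the long contours, part 1 prevents any path from $x$ from reaching distance greater than $\varepsilon s$. The remaining components thus have diameter at most $\varepsilon s$. By (R3) they cannot link two long contours, which proves (R1). Finally, a large component that meets $Q_h(x)$ must reach its ring, so part 4 gives (R4). ∎

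## 7. Intra-Mode Variance Bounds

Given its large components, the system is in a pure phase. We use this by comparing with boxes of logarithmic size that have plus boundary, as in [21, 6].

**Proposition 10.** *Fix $J>0$ and let $L=\lceil K'\log n\rceil$, with $K'$ sufficiently large in terms of $J$ and $\beta$. Then every $A\subset\Omega$ satisfies*
$$\sum_\Gamma\mu(\Omega_\Gamma)\operatorname{Var}_{\mu_\Gamma}(1_A)\le n^{-J}\mu(A)+e^{CL}\mathscr E(A).$$

*Proof.* Let $M_k$ be the event that some component has diameter in $[k,L)$. Such a component through $x$ lies inside $Q_{2L}(x)$ and contains no strand. Lemmas 7 and 8 give the first bound below, and (1) gives the second:
$$\mu(A\cap M_k)\le Cn^6e^{-ck}\mu(A)+e^{CL}\mathscr E(A),\qquad\mu_\Gamma(M_k)\le Cn^4e^{-ck}.\tag{7}$$

*The dynamics within a mode.* Fix $\Gamma$, and let $U$ be the set of faces with no corner in $V(\Gamma)$. For $\Gamma\cup\omega\in\Omega_\Gamma$, each component of $\omega$ bounds a unique set of faces inside its convex hull. Put minus spins on the mod 2 sum of these sets and plus spins elsewhere. A small component cannot enclose a large one, so all minus spins lie in $U$. Each minus cluster is enclosed by a component of $\omega$, so a minus path of diameter at least $k$ implies $M_k$.

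This identifies $\Omega_\Gamma$ with a subset of $\{\pm1\}^U$. Let $\pi$ be the Ising measure on $U$ with plus spins outside $U$, and let $P^U_t$ be its Glauber semigroup. Then $\mu_\Gamma=\pi(\cdot\mid\Omega_\Gamma)$, and flips in $U$ have the same rates as in the original dynamics.

For nonempty $B\subset\Omega_\Gamma$, put $\rho_B=\pi(\cdot\mid B)$. Let $\Phi(B)$ be the mean rate, under $\rho_B$, at which $P^U_t$ leaves $B$. A flip in $U$ leaves $\Omega_\Gamma$ only by creating a large component, which requires $M_{L/3}$ beforehand. Writing $A_\Gamma=A\cap\Omega_\Gamma$, we obtain the Dirichlet form decomposition
$$\sum_\Gamma\mu(A_\Gamma)\Phi(A_\Gamma)\le\mathscr E(A)+n^2\mu(A\cap M_{L/3}),\qquad\Phi(\Omega_\Gamma)\le n^2\mu_\Gamma(M_{L/3}).\tag{8}$$

*Comparison with the all-plus start.* Take an integer $\ell$ with $\log n\le\ell\le L$. For $x\in U$, let $U_x$ be the part of $U$ in the square of radius $\ell$ about $x$. Let $p_x$ be the probability of $\sigma_x=+1$ in $U_x$ with plus boundary. By monotonicity and (F5), there is a time $t=e^{C\ell}$ at which $\nu=\delta_+P^U_t$ satisfies
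$$\nu(\sigma_x=+1)\le p_x+e^{-\ell}\quad\text{for all }x\in U.$$

Let $R_x$ be the kernel that resamples $U_x$ according to $\pi$. For any $\pi$-reversible kernel $R$ we have $\rho_BR\le\pi/\pi(B)$, and hence
$$\|\rho_BR-\rho_B\|_{\rm TV}=\langle1_B,(I-R)1_B\rangle_\pi/\pi(B).$$
For $R=P^U_t$ and for $R=R_x$, this is at most $\alpha:=e^{C\ell}\Phi(B)$. In the second case we used (F5).

Under any boundary condition on $U_x$, reveal the minus clusters attached to minus boundary spins, together with their plus neighbors. The rest of $U_x$ has plus boundary. So if $x$ is in none of these clusters, its conditional probability of being plus is at least $p_x$. Under $\rho_BR_x$, the site $x$ is in such a cluster with probability at most $\rho_B(M_\ell)+\alpha$. It follows that
$$\rho_BP^U_t(\sigma_x=+1)\ge p_x-\rho_B(M_\ell)-3\alpha.$$
The monotone coupling places $\rho_BP^U_t$ below $\nu$. Summing the probabilities of disagreement over $x$ gives
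$$\|\rho_B-\nu\|_{\rm TV}\le Cn^2\big(e^{C\ell}\Phi(B)+\rho_B(M_\ell)+e^{-\ell}\big).\tag{9}$$

*Summation over modes.* When $A_\Gamma\ne\varnothing$,
$$\mu(\Omega_\Gamma)\operatorname{Var}_{\mu_\Gamma}(1_A)=\mu(A_\Gamma)\,\|\rho_{A_\Gamma}-\rho_{\Omega_\Gamma}\|_{\rm TV}.$$
Apply (9) to both $B=A_\Gamma$ and $B=\Omega_\Gamma$, and sum using (7) and (8). The total is at most
$$n^C\big(e^{-c\ell}+e^{C\ell-cL}\big)\mu(A)+e^{CL}\mathscr E(A).$$
Choose $\ell$ to be a large multiple of $\log n$, and then choose $K'$ large. ∎

## 8. Inter-Mode Bounds

We now build paths that lead out of any family of nonempty modes. As in the canonical path method [10], the starting point is recovered from an intermediate state and a short record.

### 8.1 Moves and rearrangements

Let $\log n\le N\le n/10$. An *$N$-carrier* is an edge set with at most $N$ edges and at most four components. An *$N$-patch* is a subset of an $N$-carrier, and an *$N$-move* is an even $N$-patch. The usual count of connected subgraphs shows that there are at most $n^8e^{CN}$ carriers and patches. Since $N\ge\log n$, powers of $n$ can be absorbed into $e^{CN}$.

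**Lemma 11.** *For $B\subset\Omega$, let $B^{(N)}$ be the set of $\eta\in B$ such that $\eta\oplus D\notin B$ for some $N$-move $D$. Then $\mu(B^{(N)})\le e^{CN}\mathscr E(B)$.*

*Proof.* Fix $D$. Each of its components bounds a set of faces in a square of side $N$. Flip these faces component by component and row by row. There are at most $N^2$ flips, and each intermediate state has the form $\eta\oplus D_j$ with $|D_j|\le3N$. One of the flips leaves $B$. For fixed $j$, the map $\eta\mapsto\eta\oplus D_j$ is injective and changes weights by a factor of at most $w^{-3N}$. Sum over $j$ and $D$. ∎

An edge set $H$ is an *$N$-rearrangement* of an edge set $F$ if there are a partition $F=F_0\cup F_1\cup F_2\cup X$ and lattice vectors $z_0=0,z_1,z_2$ such that:

1. the sets $F_i$, which may be empty, are at mutual distance at least $m/2$, and their translates $F_i+z_i$ are vertex-disjoint;
2. $H=\widetilde F\oplus Y$, where $\widetilde F=\bigcup_i(F_i+z_i)$ and $Y$ is an $N$-patch;
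3. $X$ lies in an $N$-carrier $\widehat X$ that meets every component of $F_1$ and $F_2$ and every small component of $F_0$.

**Lemma 12.** *Let $\mathcal F$ be a family of edge sets and let $B\subset\Omega$. Suppose each $F\in\mathcal F$ has an $N$-rearrangement $H\in\Omega$ and an $N$-move $D$ with the following property: $H\cup\omega\in B$ whenever $\omega$ is even, has only small components, and is vertex-disjoint from $H\cup D$. Then*
$$\sum_{F\in\mathcal F}W(F)\le e^{CN}\mu(B).$$

*Proof.* Let $B_F\subset B$ consist of those $H\cup\omega$ for which $\omega$ is vertex-disjoint from $\widetilde F\cup Y\cup D$. By (1) and Lemma 6,
$$\mu(B_F)\ge\tfrac12w^{|H|}\zeta\big(V(\widetilde F\cup Y\cup D)\big)\ge e^{-CN}\prod_iW(F_i)\ge\tfrac14e^{-CN}W(F).$$
The last step uses the separation of the $F_i$ and the monotonicity of $W$.

It remains to show that each $\eta$ lies in at most $e^{CN}$ of the sets $B_F$. Record $\widehat X,X,Y,z_1,z_2$, and for each vertex of $\widehat X$ the piece $F_i$ that contains it, if any. There are at most $e^{CN}$ records. The components of $\eta\oplus Y$ are those of the sets $F_i+z_i$ and of $\omega$. The record identifies all translates of components that meet $\widehat X$. Among the others, the large ones belong to $F_0$ and the small ones to $\omega$. Thus $\eta$ and the record determine $F$. ∎

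### 8.2 Translating an arc

Let $\gamma$ be a component of a regular mode $\Gamma$, with spine $\psi(t)$ parametrized cyclically by integer times. Each decoration is even and touches the spine. Assign it to one time $t$ at which it contains $\psi(t)$. Let $g_t$ consist of the edge from $\psi(t)$ to $\psi(t+1)$ and the decorations assigned to $t$.

For a time interval $I=[t_0,t_1)$, put $\gamma_I=\bigcup_{t\in I}g_t$. This set is connected, and its boundary is the mod 2 sum of its *ends* $\psi(t_0),\psi(t_1)$. Each of its vertices lies within $\varepsilon s$ of an *anchor* $\psi(t)$ with $t\in[t_0,t_1]$. For $d\le\delta s/2$,
$$u\in V(\gamma_I),\ \ v\in V(\gamma\setminus\gamma_I),\ \ |u-v|\le d\quad\Longrightarrow\quad u\text{ is within }d+4\varepsilon s\text{ of an end of }\gamma_I.\tag{10}$$
Indeed, (R3) joins the two anchors by a short arc. This arc passes through an end, and (R2) applies.

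From now on $N=C_\varepsilon s$, with $C_\varepsilon$ large in terms of $\beta$ and $\varepsilon$. Let $z,z'$ be lattice vectors such that $z'-z$ is parallel to an axis and $|z'-z|\le m$. If $\gamma_I$ has ends $x,y$, define
$$H_I=(\Gamma\setminus\gamma)\oplus\big((\gamma\setminus\gamma_I)+z\big)\oplus(\gamma_I+z')\oplus[x+z,x+z']\oplus[y+z,y+z'],\tag{11}$$
where brackets denote straight lattice segments.

**Lemma 13.** *Suppose that $\gamma+z$ and $\gamma+z'$ are vertex-disjoint from $\Gamma\setminus\gamma$. Then $H_I$ is an $N$-rearrangement of $\Gamma$, and extending $I$ by one time step changes $H_I$ by an $N$-move.*

*Proof.* Let $X=\gamma\cap(Q_s(x)\cup Q_s(y))$, and obtain $\widehat X$ by adding the two rings. Since $\gamma$ is large and connected, $\widehat X$ has at most two components. By (R4) it has $O_\varepsilon(s)$ edges. Take
$$F_0=\Gamma\setminus\gamma,\qquad F_1=\gamma_I\setminus X,\qquad F_2=(\gamma\setminus\gamma_I)\setminus X,\qquad z_1=z',\quad z_2=z.$$
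By (10), (R1) and (R3), these pieces are at mutual distance at least $\delta s/2>m$. Together with the hypothesis, this makes their translates vertex-disjoint. Every component of $F_1$ or $F_2$ meets $X$, and all components of $F_0$ are large. The set $Y=H_I\oplus\widetilde F$ lies in the union of $\widehat X+z$, $\widehat X+z'$ and the two segments, so it is an $N$-patch.

Adding the time $t$ to $I$ changes $H_I$ by the mod 2 sum of $g_t+z$, $g_t+z'$ and two segments joining their ends. This is an $N$-move. ∎

### 8.3 Removing the interfaces

**Proposition 14.** *There is $C_1$, depending only on $\beta$ and not on $L$, such that every union $B$ of sets $\Omega_\Gamma$ with $\Gamma\ne\varnothing$ satisfies*
$$\mu(B)\le n^{C_1}\mathscr E(B).$$

*Proof.* To each regular mode $\Gamma\in B$ we assign a path of $N$-moves in $\Omega$ that starts at $\Gamma$. Every state before the last will be an $N$-rearrangement of $\Gamma$.

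First consider the modes whose path leaves $B$, and let $H\to H\oplus D$ be the first exit. Membership in $B$ depends only on large components. So $H\cup\omega\in B^{(N)}$ for every $\omega$ as in Lemma 12. By Lemmas 11 and 12,
$$\sum_{\Gamma:\ \text{path leaves }B}W(\Gamma)\le e^{CN}\mathscr E(B).\tag{12}$$
We now construct the paths and bound the weight of the modes whose path stays in $B$.

**Case 1: $\Gamma$ has at least two components.** Choose a component $\gamma$. Translate it by unit steps toward another component, until its spine first comes within $\delta s$ of another spine. By (R1), the components remain vertex-disjoint. Lemma 13 carries out each unit step, as $I$ grows from the empty interval to the whole spine.

The final state $\Gamma'$ is a mode that violates (R3). Lemma 6 gives $W(\Gamma)\le2W(\gamma)W(\Gamma\setminus\gamma)\le2W(\Gamma')$. At most $n^4$ modes lead to a given $\Gamma'$, since it suffices to specify the moved component and its displacement. By (3), the modes in this case whose path stays in $B$ have total weight at most
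$$4n^4\mu(B\cap\mathrm{Irr}).\tag{13}$$

**Case 2: $\Gamma=\gamma$ is connected.** The spine is trivial in mod 2 homology, because $\Gamma$ and all decorations are. A noncontractible simple closed curve on the torus has a primitive homology class, which is nonzero mod 2. So the spine is contractible and lifts to a closed curve in the plane. Let $p$ be a highest point of the lift and $q$ a lowest point, each with a fixed visiting time.

*The shape near $p$ and $q$.* Follow the spine forward and backward from $p$ until it first reaches distance $s/2$, at $p_+$ and $p_-$. The arc from $p_-$ to $p_+$ is short. By (4) and the parallelogram identity,
$$|(p_+-p)+(p_--p)|=O(\sqrt\varepsilon\,s).$$
Both vectors have nonpositive vertical component, so both vertical components are $O(\sqrt\varepsilon\,s)$. By (4) again, each half of the arc lies within $O(\sqrt\varepsilon\,s)$ of its chord. Hence there is a sign $\theta_p$ such that the forward half lies within $h/10$ of the horizontal ray from $p$ in direction $\theta_pe_1$, and the backward half lies within $h/10$ of the opposite ray. The same holds at $q$, with a sign $\theta_q$.

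The same argument at a rightmost point shows that the lift has height at least $s/2$. So the arcs around $p$ and $q$ are disjoint, and (R3) shows that $p$ and $q$ are more than $\delta s$ apart on the torus.

We claim that $\theta_q=-\theta_p$. By (R2) and (R3), the vertical segment of length $2h$ centered at $p$ meets only the arc from $p_-$ to $p_+$. That arc crosses it with net sign $\theta_p$. The upper endpoint of the segment has winding number zero, so the lower endpoint has winding number $-\theta_p$. Similarly, the point at distance $h$ above $q$ has winding number $\theta_q$. A Jordan curve has only one nonzero winding number, which proves the claim. Reflecting if necessary, we assume $\theta_p=1$.

*The path.* Let $p'$ be the first point after $p$ at distance at least $m$ from $p$. Let $q'$ be the last point before $q$ at distance at least $m$ from $q$. With $z'=-me_1$,
$$|p'+z'-p|\le h,\qquad|q'+z'-q|\le h.$$
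The visits to $p,p',q',q$ cut $\gamma$ into four sets of the form $\gamma_I$. In this order, call them $\gamma_{\rm top},\gamma_{\rm right},\gamma_{\rm bot},\gamma_{\rm left}$.

Use (11), with $z=0$, to translate $\gamma_{\rm right}$ by $z'$. Then pass to
$$H^*=\gamma_{\rm left}\oplus(\gamma_{\rm right}+z')\oplus Y_p\oplus Y_q,$$
where $Y_p$ joins $p$ to $p'+z'$ and $Y_q$ joins $q$ to $q'+z'$, each by a lattice path of length at most $2h$. This last step adds mod 2 the sets $\gamma_{\rm top},\gamma_{\rm bot},Y_p,Y_q$ and the two segments of (11). It is therefore an $N$-move.

*The cost of rejoining the arcs.* Put $F=\gamma_{\rm left}\cup\gamma_{\rm right}$. We show that $H^*$ is a $Ch$-rearrangement of $F$.

Suppose $u\in V(\gamma_{\rm left})$ and $v\in V(\gamma_{\rm right})$ satisfy $|u-v|\le m$. Their anchors $u_0,v_0$ are joined by a short arc, which passes through $p$ and $p'$ or through $q$ and $q'$. In the first case, two applications of (4) give
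$$|u_0-p|+m\le|u_0-v_0|+2\varepsilon s\le|u-v|+4\varepsilon s.$$
The second case is the same with $q$ in place of $p$. So the two sets are at distance at least $m-4\varepsilon s\ge m/2$. Moreover, $\gamma_{\rm left}$ can meet $\gamma_{\rm right}+z'$ only within $5\varepsilon s$ of $p$ or $q$.

We may therefore take
$$X=\gamma_{\rm left}\cap(Q_h(p)\cup Q_h(q)),\qquad F_0=\gamma_{\rm left}\setminus X,\qquad F_1=\gamma_{\rm right},\qquad F_2=\varnothing,$$
with $z_1=z'$ and $Y=X\oplus Y_p\oplus Y_q$. For $\widehat X$, take the edges of $\gamma$ in $Q_h(p)$, $Q_h(q)$ and $Q_h(p')$, together with the three rings. By (R4), $\widehat X\cup Y_p\cup Y_q$ is a $Ch$-carrier, with $C$ independent of $\varepsilon$.

Let $\mathcal F$ be the family of sets $F$ arising from modes whose path stays in $B$. Lemma 12, with $D=\varnothing$, gives
$$\sum_{F\in\mathcal F}W(F)\le e^{Ch}\mu(B).\tag{14}$$

*The gain from the deleted pieces.* Fix $F\in\mathcal F$. It determines the set $\partial F=\{p,p',q,q'\}$. Let $V'$ be the set of vertices of $F$ at distance at least $h$ from $\partial F$, and let $G=\mathbb T^*\setminus V'$.

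If $\Gamma$ gives rise to $F$, then $\Gamma\setminus F=\gamma_{\rm top}\cup\gamma_{\rm bot}$ lies in $G$ by (10) with $d=0$. For even $\omega\subset\mathbb T^*\setminus V(\Gamma)$, the set $(\Gamma\setminus F)\cup\omega\subset G$ has boundary $\partial F$. It determines $\Gamma\setminus F$ as the union of its components that meet $\partial F$. Therefore
$$\sum_{\Gamma\mapsto F}W(\Gamma)\le w^{|F|}\frac{Z_{\partial F}(G)}{Z(\mathbb T^*)}=w^{|F|}\zeta(V')\langle\partial F\rangle_G\le e^{Ch-cm}W(F).\tag{15}$$
For the last step, (R4) and Lemma 6 give $\zeta(V')\le e^{Ch}\zeta(V(F))$. Also, $p$ is at distance at least $m/2$ from the other three points of $\partial F$, so $\langle\partial F\rangle_G\le Ce^{-cm}$ by (F2) and (1).

By (14) and (15), the modes in Case 2 whose path stays in $B$ have total weight at most $e^{Ch-cm}\mu(B)$.

**Conclusion.** Combining this with (3), (12) and (13) gives
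$$\mu(B)\le Cn^4\mu(B\cap\mathrm{Irr})+2e^{Ch-cm}\mu(B)+e^{CN}\mathscr E(B).$$
Since $c,C$ do not depend on $\varepsilon$, our choice of $\varepsilon$ makes $Ch\le cm/2$. By Lemma 9, the right side is then at most $\frac12\mu(B)+e^{CN}\mathscr E(B)$. Finally, $N=O(\log n)$ with a constant that depends only on $\beta$. ∎

## 9. Proof of Main Result

We first prove the isoperimetric form of the theorem.

**Theorem 15 (Conductance Bound).** *There is $C_2$, depending only on $\beta$, such that $\mu(A)\le n^{C_2}\mathscr E(A)$ for every $A\subset\Omega$ with $\mu(A)\le\frac12$.*

*Proof.* Take $C_1$ from Proposition 14. Then choose $L\ge10s$ as in Proposition 10, with $J=C_1+3$. Put
$$a_\Gamma=\mu_\Gamma(A),\qquad\mathcal V=\sum_\Gamma\mu(\Omega_\Gamma)\,a_\Gamma(1-a_\Gamma),\qquad B=\bigcup_{\Gamma:\ a_\Gamma>2/3}\Omega_\Gamma.$$
Then $\mu(A\oplus B)\le3\mathcal V$. The total jump rate is at most $n^2$, so $\mathscr E(B)\le\mathscr E(A)+3n^2\mathcal V$. By (3) we have $a_\varnothing\le5/9$, so Proposition 14 applies to $B$. Together with Proposition 10, it gives
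$$\mu(A)\le3\mathcal V+n^{C_1}\big(\mathscr E(A)+3n^2\mathcal V\big)\le\frac6n\,\mu(A)+7n^{C_1+2}e^{CL}\mathscr E(A).$$
Since $L=O(\log n)$, rearranging proves the claim. ∎

*Proof of Theorem 1.* The chain on $\Omega$ is reversible and has total jump rate at most $n^2$. By Theorem 15 and Cheeger's inequality [14], its spectral gap is at least $n^{-2C_2}/(2n^2)$. This proves the theorem for large $n$. For each of the finitely many remaining $n\ge3$ the chain is irreducible, so increasing $C_*$ covers them. ∎
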